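# The exact rate at which Kähler–Einstein hypersurfaces degenerate to pairs of pants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruan proved that the Kähler–Einstein metrics on tropically degenerating hypersurfaces of $(\mathbb C^*)^{n+1}$ converge to those on generalized pairs of pants. We prove that the error has exact order $(\log|t|)^{-2}$ and compute its leading term. This term is a sum of higher-dimensional Eisenstein functions, weighted by the inverse squares of the tropical edge lengths. The result also covers non-simplicial subdivisions and compact normal crossing degenerations. For every stable degeneration of canonically polarized manifolds we prove a weaker explicit rate.

## 1. Introduction

Throughout, KE means $\mathrm{Ric}\,\omega=-\omega$. We write
$$dd^c=i\partial\bar\partial,\qquad [a]=i\partial a\wedge\bar\partial a,\qquad \Delta a=\mathrm{tr}_\omega dd^ca,\qquad |\partial a|^2=\mathrm{tr}_\omega[a].$$

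### Previous results

Ruan [R3] considered $X_t=\{\sum t^{w_m}z^m=0\}\subset(\mathbb C^*)^{n+1}$, with weights $w$ inducing a triangulation. He proved Cheeger–Gromov convergence of the complete KE metrics to those of the pairs of pants. The strongest related results I know are the following.

* Convergence holds for compact normal crossing and toroidal degenerations (Tian [Ti], Leung–Lu [LL], Ruan [R1, R2]). Song [So] and Song–Sturm–Wang [SSW] proved it for all stable degenerations, with limit the Berman–Guenancia metric [BG]. Uniform bounds on the potentials are in [DGG]. These convergence theorems give no rate.
* Zhang [Z] obtained subsequential collapsed limits and identified them over zero-dimensional strata. J. Sun [Su] recently applied this to Bergman embeddings.
* For curves, Wolpert [W] and Obitsu–Wolpert [OW] showed that the error has order $(\log|t|)^{-2}$, with an Eisenstein series as coefficient. Melrose–Zhu [MZ] gave a full expansion.
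* Fu–Hein–Jiang [FHJ] gave a gluing description of special families of surfaces acquiring an isolated complex hyperbolic cusp.

To my knowledge, no rate was known in dimension $n\ge2$ for Ruan's family or for normal crossing degenerations.

### Two settings

In each setting a manifold $X$ of dimension $n\geq 1$ degenerates as $\tau\to\infty$, and $Y$ is one piece of the limit. The boundary divisors of $Y$ are indexed by a letter $F$. Each has a cusp coordinate $x_F$ and a neck length $L_F\geq c\tau$.

**(T) Hypersurfaces in a torus.** Let $B\subsetneq A\subset\mathbb Z^{n+1}$ be finite, with $Q=\mathrm{conv}\,B$ of dimension $n+1$. Let $f=\sum_{m\in A}c_mz^m$ with all $c_m\ne0$. The partial sum $f_B$ over $B$ is fixed, and
$$\tau_m=-\log|c_m|^2,\qquad \tau=\min_{m\in A\setminus B}\tau_m\to\infty .$$
We assume that, for a fixed $\kappa>0$,
$$\Big|\sum c_mz^m\,(1,m)\Big|\ge\kappa\max|c_mz^m|\quad\text{on }(\mathbb C^*)^{n+1}.\tag{1}$$
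Put $X=\{f=0\}$ and $Y=\{f_B=0\}$.

The index $F$ runs over the facets of $Q$. Let $h_F$ be the primitive integral affine function that vanishes on $F$ and is nonnegative on $Q$. Choose a lattice vector $e$ on which its linear part equals $1$, and set
$$x_F=-\log|z^e|^2,\qquad L_F=\min_{h_F(m)<0}\frac{\tau_m}{|h_F(m)|}\in(0,\infty].$$
With $a^B_m=2n+4+\log\big(\sum_{k\in B}|c_kz^k|^2/|c_mz^m|^2\big)$, put
$$\rho=\sum_{m\in B}a^B_m,\qquad \rho_F=\sum_{m\in B\cap F}a^B_m .$$

**(N) Normal crossings.** Let $\mathcal X\to\mathbb D$ be a projective family with smooth total space, connected fibres and relatively ample canonical bundle. Suppose it is smooth over $t\neq0$, and that $X_0=Y_0+\dots+Y_N$, $N\ge1$, is reduced with simple normal crossings. Put
$$X=X_t,\qquad Y=Y_0\setminus\bigcup_{i\ge1}Y_i,\qquad \tau=-\log|t|^2.$$
Let $s_i$ define $Y_i$, and let $a_i=-\log\|s_i\|^2$, with the Hermitian metrics scaled so that the $a_i$ are large. The index $F$ runs over those $i\geq 1$ with $Y_i\cap Y_0\ne\emptyset$. Set
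$$x_i=a_i,\qquad L_i=\tau,\qquad \rho=1+\sum_{j\ge1}a_j,\qquad \rho_i=\rho-a_i .$$

In both settings $X$ and $Y$ carry unique complete KE metrics $\omega_X$ and $\omega$; see §§4–5. Fix a small $\varepsilon_0>0$ and define on $Y$
$$C_F=\{\rho_F<\varepsilon_0\rho\},\qquad \mu=\min_F\rho_F/\rho .$$
The notation $T=\mathcal O(g)$ means $|\nabla^kT|\le C_k\,g$ for every $k\geq 0$, uniformly in $\tau$.

### New results

**Theorem 1.** *In settings (T) and (N) there are $b,\delta,\varepsilon>0$ with the following properties.*

*(a) For each $F$ there is a unique function $E_F$ on $Y$ such that*
$$\Delta E_F=E_F,\qquad E_F=\mathbf 1_{C_F}\,x_F^2+O(\rho^2\mu^b).$$
*It is everywhere positive.*

*(b) For large $\tau$, displacement normal to $Y$ defines an embedding $\psi:\{\rho<\varepsilon\tau\}\to X$, holomorphic up to $\mathcal O(e^{-c\tau})$. On this whole region,*
$$\log\frac{\psi^*\omega_X^n}{\omega^n}=\frac{\pi^2}{3}\sum_F\frac{E_F}{L_F^2}+\mathcal O\big((\rho/\tau)^{2+\delta}\big),$$
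$$\psi^*\omega_X=\omega+\frac{\pi^2}{3}\sum_F\frac{dd^cE_F}{L_F^2}+\mathcal O\big((\rho/\tau)^{2+\delta}\big).$$

For $n=1$, $E_F$ is $16\pi^2$ times the sum of the Eisenstein series $E(\cdot,2)$ over the cusps belonging to $F$. The leading coefficient then agrees with the constant $\frac{4\pi^4}{3}(\log|t|)^{-2}$ of [OW].

Given $w:A\to\mathbb R$, call a *cell* any nonempty set on which $w$ agrees with one of its affine minorants.

**Corollary 2.** *Let $X_t=\{\sum_{m\in A} b_mt^{w_m}z^m=0\}$, where $A$ affinely spans $\mathbb R^{n+1}$, $b_m\ne0$, and $w$ is not affine. Assume either that the cells are affinely independent (Ruan's case), or that $w$ is arbitrary and $(b_m)$ is generic. Let $B$ be a maximal cell, and rescale so that $w=0$ on $B$. Then, in $C^\infty_{\rm loc}(Y)$,*
$$\psi^*\omega_{X_t}=\omega+\frac{\pi^2}{12(\log|t|)^2}\sum_F\frac{dd^cE_F}{\ell_F^2}+O\big(|\log|t||^{-2-\delta}\big).$$
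*Here $\ell_F=\min_{h_F(m)<0}w_m/|h_F(m)|$ is the lattice length of the tropical edge dual to $F$. At every point of $Y$,*
$$|\psi^*\omega_{X_t}-\omega|\asymp(\log|t|)^{-2}.$$

The lower bound refers to the identification $\psi$. It persists for any identification that differs from $\psi$ by $o(\tau^{-2})$ in $C^1_{\rm loc}$.

Following [So], a *stable degeneration* is a flat projective family $\mathcal X\to\mathbb D$, smooth over $t\ne0$, such that $\mathcal X$ has canonical singularities, $K_{\mathcal X/\mathbb D}$ is a relatively ample $\mathbb Q$-line bundle, and $X_0$ is semi-log canonical.

**Theorem 3.** *For every stable degeneration, with $\tau=-\log|t|^2$, the KE metrics satisfy*
$$\omega_t-\omega_0=O\Big(\frac{\log\tau}{\tau}\Big)\quad\text{in }C^\infty_{\rm loc}(X_0^{\rm reg}),$$
*in any local holomorphic trivialization of the family.*

I do not claim that this last rate is optimal. By Theorem 1, no rate better than $\tau^{-2}$ holds in general.

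## 2. Analytic tools

A *uniform atlas* for a Hermitian metric assigns to each point a local biholomorphism from a ball of fixed radius, centred at that point. In each such chart the metric must be uniformly equivalent to the Euclidean metric, with all derivatives bounded. These are the usual quasi-coordinates, and $\mathcal O$-estimates can be read in them. We shrink the radius freely.

We use the following theorem of Cheng–Yau [CY]; see [Ko, TY] for quasi-coordinates.

> Let $V$ be a volume form such that $\omega_V=dd^c\log V$ is a complete Kähler metric with a uniform atlas, and $\log(V/\omega_V^n)=\mathcal O(1)$. Then there is a complete KE metric $\omega$ with $\omega\ge c\,\omega_V$ and $\omega=\mathcal O(1)$. The constants depend only on the given bounds.

Complete KE metrics are unique, by Yau's Schwarz lemma [Y].

On a KE manifold put
$$\mathcal M(v)=\log\frac{(\omega+dd^cv)^n}{\omega^n}-v .$$
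Then
$$\mathcal M(v_1)-\mathcal M(v_0)=(\mathcal L-1)(v_1-v_0),\tag{2}$$
where $\mathcal L$ is the average of the Laplacians of the metrics on the segment from $\omega+dd^cv_0$ to $\omega+dd^cv_1$.

For $x=-\log|z|^2$, the KE metric of the annulus $\{0<x<L\}$ is $\lambda_L(x)[x]$, where
$$\lambda_L=\frac{2(\pi/L)^2}{\sin^2(\pi x/L)},\qquad\lambda_\infty=\frac2{x^2}.$$
We have $\log(\lambda_L/\lambda_\infty)=U(x/L)$, where
$$U(\theta)=2\log\frac{\pi\theta}{\sin\pi\theta}=\frac{\pi^2}3\theta^2+O(\theta^4),\qquad 1+\tfrac12\theta^2U''=e^{U}.\tag{3}$$

**Lemma 4 (stability).** *Let $(M,\omega)$ be complete KE with a uniform atlas. Let $q>0$ be continuous, with $\log q$ uniformly Lipschitz where $q$ is small. Let $\alpha$ be a real 2-form defined where $q$ is small. Suppose that in each chart there*
$$\alpha=\alpha_0+\mathcal O(\eta),\qquad \eta\le Cq,$$
*where $\alpha_0$ is a KE form on the chart with $\alpha_0\ge c\,\omega$ and $\alpha_0=\mathcal O(1)$. Put $u=\log(\alpha^n/\omega^n)$. Then, for some $\gamma\in(0,1)$ and for $q$ small,*
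$$\alpha=\omega+dd^cu+\mathcal O(\eta),\qquad \mathcal M(u)=\mathcal O(\eta),\qquad u=\mathcal O(q^\gamma).$$

*Proof.* The function $u_0=\log(\alpha_0^n/\omega^n)$ satisfies $\alpha_0=\omega+dd^cu_0$ and $\mathcal M(u_0)=0$. Since $u-u_0=\mathcal O(\eta)$, the first two claims follow, and $u=\mathcal O(1)$.

By (2), $(\mathcal L-1)u=\mathcal O(q)$ for a uniformly elliptic $\mathcal L$ with coefficients $\mathcal O(1)$. Take a chart ball $\{|y|\le r\}$ about $p$, of uniform radius, on which $q\le2q(p)$. Let $S$ be the supremum of $|u|$ on it. For a small fixed $\lambda>0$, the function
$$S\,\frac{1+\lambda|y|^2}{1+\lambda r^2}+Cq(p)$$
is an upper barrier for $\pm u$. Hence $|u(p)|\le\vartheta S+Cq(p)$ with a fixed $\vartheta<1$.

Thus $S(s)=\sup_{q\le s}|u|$ satisfies $S(s)\le\vartheta S(2s)+Cs$. Iteration gives $S(s)\le Cs^\gamma$, and Schauder estimates bound the derivatives. ∎

The next lemma is a variant of Yau's Schwarz lemma. Its sharp constant $\frac12$ produces the exponent $2$ in Theorem 1.

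**Lemma 5.** *On a complete KE manifold, let $a\ge1$ satisfy $da=\mathcal O(a)$ and $dd^ca=\mathcal O(1)$. Then for all $R\ge1$,*
$$|\partial\log(a+R)|^2\le\tfrac12+C/R .$$

*Proof.* Put $v=\log(a+R)$ and $W=|\partial v|^2\le C$. Then $v_{i\bar j}=-v_iv_{\bar j}+\mathcal O(1/R)$, so $\Delta v=-W+\mathcal O(1/R)$. In a unitary frame, differentiation and Bochner's formula give
$$W_j=\sum_i v_{ij}v_{\bar i}-Wv_j+O(1/R),$$
$$\Delta W=\sum|v_{ij}|^2+W^2-2\,\mathrm{Re}\langle\partial W,\partial v\rangle-W+O(1/R).$$
Suppose $W_*=\sup W\ge\frac12$. The Omori–Yau principle gives points along which $W\to W_*$, $\partial W\to0$ and $\limsup\Delta W\le0$. Along them, the first identity gives $\liminf\sum|v_{ij}|^2\ge W_*^2-C/R$. The second then gives $2W_*^2-W_*\le C/R$. ∎

## 3. Proof of Theorem 1

In §§4–5 we construct $\psi$, holomorphic up to $\mathcal O(e^{-c\tau})$, and a uniform atlas on the connected manifold $Y$. We also verify the following properties for some $\gamma\in(0,1)$, where $u=\log(\psi^*\omega_X^n/\omega^n)$.

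**(P1)** The function $\rho$ is proper, $1\le\rho_F\le\rho$, and $\rho_F+\rho_{F'}\ge c\rho$ for $F\ne F'$. Each of $\rho,\rho_F$ satisfies the hypotheses of Lemma 5. At every point where $\rho$ is large, there are an index $F$ and a tangent vector $v$ with
$$|v|\le C,\qquad|\partial\rho_F(v)|\le C,\qquad|\partial\rho(v)|\ge c\rho .$$

**(P2)** On $C_F$ we have $x_F\asymp\rho$, $dx_F=\mathcal O(\rho)$, $dd^cx_F=\mathcal O(1)$, and
$$2|\partial x_F|^2=x_F^2\,(1+\mathcal O(\mu^\gamma)).$$

**(P3)** On $\{\rho<\varepsilon\tau\}$,
$$u=\mathcal O((\rho/\tau)^\gamma),\qquad \mathcal M(u)=\mathcal O(e^{-c\tau}),\qquad \psi^*\omega_X=\omega+dd^cu+\mathcal O(e^{-c\tau}).$$

**(P4)** On $C_F\cap\{\rho<\varepsilon\tau\}$ we have $u=U(x_F/L_F)+\mathcal O(\mu^\gamma)$.

By (P1), the sets $C_F$ are disjoint, $\mu\ge1/\rho$, and $\prod_F(\rho_F/\rho)\asymp\mu$.

### Step 1. A supersolution of degree greater than two

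Let $d$ be the number of indices $F$, and put $b=\min(\gamma,1/d)$. Define
$$G_s=(\rho+R)^{s-db}\prod_F(\rho_F+R)^b .$$
For fixed $R$ we have $G_s\asymp\rho^s\mu^b$ and $|dd^cG_s|\le CG_s$. We claim that, for $R$ large and $\delta\in(0,1)$ small,
$$(\Delta-1)G_s\le-c\,G_s\qquad(2\le s\le2+\delta).\tag{4}$$

Put $\xi_0=\partial\log(\rho+R)$ and $\xi_F=\partial\log(\rho_F+R)$. Put $b_0=s-db\ge1$ and $b_F=b$, so that $\sum b_j=s$. Then
$$\begin{aligned}\frac{\Delta G_s}{G_s}&=\Big|\sum b_j\xi_j\Big|^2-\sum b_j|\xi_j|^2+O(1/R)\\&=(s-1)\sum b_j|\xi_j|^2-\sum_{j<k}b_jb_k|\xi_j-\xi_k|^2+O(1/R).\end{aligned}$$
Lemma 5 gives $|\xi_j|^2\le\frac12+C/R$. At every point there is also a definite gain.

* If $\rho\ge R$, evaluating on the vector of (P1) gives $|\xi_0-\xi_F|\ge c$ for some $F$.
* If $\rho\le R$, Lemma 5 with $R/2$ gives $|\xi_0|^2\le\frac9{16}(\frac12+C/R)$.

Therefore
$$\Delta G_s/G_s\le \tfrac12s(s-1)-c_1+C/R,$$
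with $c_1>0$ independent of large $R$ and of $s\in[2,3]$. This proves (4).

### Step 2. The functions $E_F$

Let $\chi_F$ be a cutoff function of $\rho_F/\rho$, supported in $C_F$ and equal to $1$ where $\rho_F\le\varepsilon_0\rho/2$. We have
$$(\Delta-1)(\chi_Fx_F^2)=\mathcal O(\rho^2\mu^b).$$
Where $\rho_F<\varepsilon_0\rho/2$, this follows from (P2) and $\rho\le\rho^2\mu$. On the rest of the support, $\mu\asymp1$.

Solve $(\Delta-1)e=-(\Delta-1)(\chi_Fx_F^2)$ with zero boundary values on an exhaustion of $Y$. By (4), the solutions satisfy $|e|\le CG_2$. Schauder estimates give a subsequential limit, and hence a solution of $\Delta E_F=E_F$ with
$$E_F=\chi_Fx_F^2+\mathcal O(\rho^2\mu^b).\tag{5}$$

Suppose now that $\Delta v=v$ and $v\ge-CG_2$. For each $\eta>0$, the supersolution $v+\eta G_{2+\delta}$ is positive outside a compact set, so it is nonnegative everywhere. Thus $v\ge0$.

Applied to both signs of a difference of solutions, this proves uniqueness. It also gives $E_F\ge0$. By (5), $E_F\not\equiv0$, so the strong maximum principle gives $E_F>0$. This proves (a).

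### Step 3. An approximate solution

Put $q=\rho/\tau$ and $\tilde U(\theta)=U(\theta)-\pi^2\theta^2/3$. Where $q$ is small, define
$$\hat u=\sum_F\Big(\frac{\pi^2}{3L_F^2}E_F+\chi_F\,\tilde U(x_F/L_F)\Big)=\mathcal O(q^2).$$
We claim that
$$\mathcal M(\hat u)=\mathcal O(q^4\mu^b).\tag{6}$$

Write $\mathcal M(v)=(\Delta-1)v+\mathcal N(dd^cv)$, where $\mathcal N(H)=\log\det(1+H)-\mathrm{tr}\,H$ vanishes to second order. Since $(\Delta-1)E_F=0$ and $\tilde U=O(\theta^4)$, we have $\mathcal M(\hat u)=\mathcal O(q^4)$. This proves (6) where $\mu\ge\varepsilon_0/2$.

Elsewhere, exactly one $\chi_F$ equals $1$ and the others vanish. Put $\theta=x_F/L_F$. By (5) and (P2),
$$\hat u=U(\theta)+\mathcal O(q^2\mu^b),\qquad dd^c\hat u=L_F^{-2}U''(\theta)[x_F]+\mathcal O(q^2\mu^b).\tag{7}$$
The rank-one form in (7) has trace $\frac12\theta^2U''+\mathcal O(q^2\mu^b)$. Hence
$$\mathcal N(dd^c\hat u)=\log(1+\tfrac12\theta^2U'')-\tfrac12\theta^2U''+\mathcal O(q^4\mu^b).$$
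The operator $\frac12\theta^2\partial_\theta^2-1$ annihilates $\theta^2$, so (P2) also gives
$$(\Delta-1)\hat u=(\Delta-1)\tilde U(\theta)=\tfrac12\theta^2U''-U+\mathcal O(q^4\mu^b).$$
When we add these, the main terms cancel by (3). This proves (6).

### Step 4. Comparison

Since $q,\mu\ge1/\tau$ on our region, $e^{-c\tau}\le Cq^4\mu^b$. By (2), (P3) and (6),
$$(\mathcal L-1)(u-\hat u)=\mathcal O(q^4\mu^b),$$
where the coefficients of $\mathcal L-\Delta$ are $\mathcal O(q^\gamma)$. Fix $\varepsilon_1$ so small that (4) holds for $\mathcal L$, with a smaller $c$, on the compact set $\{q\le\varepsilon_1\}$.

On the boundary of this set, $|u-\hat u|\le C\mu^b$. Where $\mu<\varepsilon_0/2$ this follows from (P4) and (7). Elsewhere it follows from the boundedness of $u$ and $\hat u$.

A large fixed multiple of $\tau^{-2-\delta}G_{2+\delta}\asymp q^{2+\delta}\mu^b$ is therefore a barrier for $\pm(u-\hat u)$. The maximum principle and Schauder estimates give
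$$u-\hat u=\mathcal O(q^{2+\delta}\mu^b)\quad\text{on }\{q\le\varepsilon_1/2\}.$$
The $\tilde U$ terms are $\mathcal O(q^4)$, so the first formula of (b) follows. The second follows from (P3). ∎

## 4. Verification in setting (T)

### 4.1 Uniform geometry

Let $f$ satisfy (1). Put $Z_m=c_mz^m$, $|Z|^2=\sum|Z_m|^2$, and
$$a_m=2n+4+\log\frac{|Z|^2}{|Z_m|^2},\qquad\hat\omega=dd^c\log|Z|^2,\qquad\beta=\sum_{m\in A}\frac{[a_m]}{a_m^2}.$$

**Lemma 6.** *The hypersurface $X$ has a complete KE metric $\omega_X\asymp\beta|_X$, and the two metrics have a common uniform atlas. The constants depend only on $A$ and $\kappa$.*

*Proof. Charts.* Fix a point $z^0$ of the torus. Choose $m_0$ maximizing $|Z_m(z^0)|$, so that $a_{m_0}(z^0)$ is minimal and bounded. Define
$$\|v\|^2=\sum_m\frac{|\langle m-m_0,v\rangle|^2}{a_m(z^0)^2}\le C|v|^2 .\tag{8}$$
Our ambient chart is $z=z^0e^v$ for $\|v\|<1/8$, with linear coordinates $y$ that are orthonormal for $\|\cdot\|$. In this chart,
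$$|Z_m/Z_{m_0}|\le Ce^{-3a_m(z^0)/8}.\tag{9}$$

Cauchy estimates give $a_{m_0}=\mathcal O(1)$. Since $a_m=a_{m_0}-\log|Z_m/Z_{m_0}|^2$, we get
$$da_m=\mathcal O(a_m),\qquad dd^ca_m=\hat\omega=\mathcal O(1).\tag{10}$$
Also $\langle m-m_0,v\rangle=\partial a_{m_0}(v)-\partial a_m(v)$, so $\beta\asymp\|\cdot\|^2$. These charts thus form a uniform atlas for $\beta$. The metric $\beta$ is complete, because $\log\sum a_m$ is proper and has bounded gradient.

The holomorphic function $f/Z_{m_0}$ is bounded in the chart. If $z^0\in X$, its differential at $z^0$ is bounded below, by (1) and (8). So $X$ is a graph over a ball of uniform radius in a hyperplane. This gives a uniform atlas on $X$.

*Reference volume form.* We modify Ruan's formula [R3, §5] by summing over all affine bases $S\subset A$ of $\mathbb R^{n+1}$:
$$h=\sum_S\prod_{m\in S}a_m^{-2},\qquad V=h\,|Z|^2\,\Big|\frac{d\log z_1\wedge\dots\wedge d\log z_{n+1}}{df}\Big|^2 .$$
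Let $S_*$ give the largest term of $h$ at $z^0$. By basis exchange we may assume $m_0\in S_*$. Again by exchange, each $m\in A$ is an affine combination of those $k\in S_*$ with $a_k\le a_m$. The form $\partial a_m$ is affine in $m$, so at $z^0$
$$\beta\le C\sum_{k\in S_*}[a_k]/a_k^2 .$$

By Cauchy–Binet, the Gram determinant of (8) is comparable to $h(z^0)$. With (10), this shows that the logarithm of the density of $V$ in our charts is $\mathcal O(1)$.

Finally, let $p_S=h^{-1}\prod_{m\in S}a_m^{-2}$, so that $p_{S_*}\ge c$. Convexity of log-sum-exp gives
$$dd^c\log V\ge\hat\omega+2\sum_Sp_S\sum_{m\in S}\Big(\frac{[a_m]}{a_m^2}-\frac{\hat\omega}{a_m}\Big)\ge c\,\beta ,$$
because $|S|=n+2$ and $a_m\ge2n+4$. The Cheng–Yau theorem now applies. ∎

Condition (1) passes to $f_B$ as $\tau\to\infty$. It then passes to each facet sum $f_F=\sum_{m\in B\cap F}c_mz^m$ as $x_F\to\infty$. So Lemma 6 applies to $Y$. It also applies to the hypersurface $D_F\subset(\mathbb C^*)^n$ defined by $f_F$, which is a finite set if $n=1$.

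The manifold $Y$ is connected. Indeed, its closure in the toric variety of $Q$ is an ample divisor transverse to the orbits, and so is connected and normal.

### 4.2 Property (P1)

We have $\rho\asymp1+|\log|z||$, and (10) gives the hypotheses of Lemma 5. Up to a bounded error, $a_m^B$ equals
$$\hat a(m)=\max_{k\in B}\log|z^k|^2-\log|z^m|^2 .$$
This is an affine function of $m$, nonnegative on $Q$. Two distinct facets affinely span $\mathbb R^{n+1}$, so $\rho_F+\rho_{F'}\ge c\rho$.

By Farkas' lemma, $\hat a$ is a nonnegative combination of the $h_F$. If $\rho$ is large, some $F$ has coefficient at least $c\rho$. Then $a^B_m\ge c\rho$ for all $m\in B\setminus F$, and $m_0\in F$.

Let $v$ be $\rho$ times the linear part of $h_F$, viewed as a vector in logarithmic coordinates. Then
$$\|v\|\le C,\qquad\partial a^B_m(v)=-\rho\,h_F(m)+O(e^{-c\rho}),\qquad\partial(f_B/Z_{m_0})(v)=O(e^{-c\rho}).$$
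By (1), a correction of Euclidean length $O(e^{-c\rho})$ makes $v$ tangent to $Y$. This proves (P1).

### 4.3 Dropping small monomials

Let $f'$ be $f_B$ or $f_F$, with support $A'$, and let $X'=\{f'=0\}\subset(\mathbb C^*)^{n+1}$. Suppose that at $z^0\in X'$ we have $a_m\ge c\sigma$ for all $m\notin A'$, where $\sigma$ is large.

By (9), $(f-f')/Z_{m_0}=\mathcal O(e^{-c\sigma})$ in the ambient chart. So $X$ and $X'$ are holomorphic graphs over the same hyperplane, and the graphs differ by $\mathcal O(e^{-c\sigma})$.

The complex normal line to $X'$ for the flat metric $|d\log z|^2$ is spanned by
$$\nu=\sum_{m\in A'}\overline{(Z_m/Z_{m_0})}\,(m-m_0).$$
Its components are $\mathcal O(1)$, and $|\nu|\ge c$. By the implicit function theorem, the equation $f(ze^{\lambda\nu})=0$ has a unique small solution $\lambda=\mathcal O(e^{-c\sigma})$.

This defines a map $z\mapsto ze^{\lambda\nu}$ from the region of $X'$ under consideration to $X$, independently of charts. It is injective because, by (1), $X'$ has a flat tubular neighbourhood of uniform radius. In the common graph coordinates it is the identity up to $\mathcal O(e^{-c\sigma})$.

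Suppose in addition that (8) is uniformly equivalent on $X'$ to a KE metric with a uniform atlas. Then the pullback of $\omega_X$ satisfies the chart hypothesis of Lemma 4, with $\eta=e^{-c\sigma}$. We use this twice.

**The bulk.** Take $f'=f_B$ and $\sigma=\tau$, and call the map $\psi$. Where $\rho<\varepsilon\tau$, we have $a_m\ge\tau/2$ for $m\notin B$ and $a_m=a_m^B+o(1)$ for $m\in B$. The terms of (8) with $m\in B$ sum to at least $c|v|^2/\rho^2$, so they dominate the others. Hence the norms (8) for $f$ and $f_B$ are equivalent. Lemma 4 on $Y$, with $q=\rho/\tau$, gives (P3).

**The necks.** Change lattice coordinates and multiply $f$ by a monomial, so that $h_F(m)=m_{n+1}$ and $x=x_F=-\log|z_{n+1}|^2$. Write $z=(z',z_{n+1})$ and $L=L_F$. Put
$$r=1+|\log|z'||,\qquad\sigma'=\min(x,L-x),\qquad\sigma=\min(\sigma',\tau),\qquad q=r/\sigma .$$
We work on $D_F\times\{0<x<L\}$ with its complete KE metric $\omega_{D_F}+\lambda_L[x]$. For this metric $\log q$ is uniformly Lipschitz.

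Where $q$ is small, the monomials of $f_F$ dominate, and
$$a_m=\tau_m+h_F(m)\,x+O(r).$$
The definition of $L$ then gives three facts.

* $a_m\ge c\sigma$ for $m\notin B\cap F$.
* $a_m\ge c\sigma'$ whenever $h_F(m)\ne0$.
* $a_m\le C\sigma'$ for some $m$ with $h_F(m)\ne0$. If $x\le L/2$, take $m\in B\setminus F$. Otherwise take an $m$ realizing $L$.

The terms of (8) with $m\in B\cap F$ are comparable to the corresponding squared norm $\|v'\|_F^2\ge c|v'|^2/r^2$ for $f_F$. Therefore
$$\|v\|^2\asymp\|v'\|_F^2+|v_{n+1}|^2/\sigma'^2 .$$
Since $\lambda_L\asymp\sigma'^{-2}$, this is equivalent to the product metric. Lemma 4 gives, in the graph coordinates,
$$\omega_X=\omega_{D_F}+\lambda_L(x)[x]+\mathcal O(q^\gamma).\tag{11}$$
The same argument with $A=B$ and $L=\tau=\infty$ gives
$$\omega=\omega_{D_F}+\lambda_\infty(x)[x]+\mathcal O((r/x)^\gamma).\tag{12}$$

We always have $\rho\asymp r+|x|$ and $\rho_F\ge cr$. If $x<0$, then also $\rho_F\ge|x|-Cr$. So on $C_F$ we have $x\asymp\rho$ and $r\asymp\rho_F$, whence $r/x\asymp\mu$. Now (12) gives (P2).

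If moreover $\rho<\varepsilon\tau$, then $\sigma=x$, and $\psi$ is the identity up to $\mathcal O(e^{-cx})$ in the graph coordinates. The ratio of the volume forms of (11) and (12) gives (P4). This completes setting (T).

### 4.4 Proof of Corollary 2

We first check (1) for small $t$. If it fails for every $\kappa$, there are $t_j\to0$ and $z_j$ such that the vectors $(b_mt_j^{w_m}z_j^m)_m$, scaled to unit vectors $Z_j$, converge to some $Z^*$ with $\sum Z_m^*(1,m)=0$. Let $\Sigma$ be the support of $Z^*$.

There are affine functions $l_j$ with
$$w_m-l_j(m)=\log|Z_{j,m}|/\log|t_j|+o(1).$$
This quantity is at least $-o(1)$ on $A$ and tends to $0$ on $\Sigma$. The set $\{(w-l)|_\Sigma: l\le w,\ l\text{ affine}\}$ is a polyhedron, hence closed. So it contains $0$, and $\Sigma$ lies in a cell.

In Ruan's case this contradicts affine independence. In general, $w$ is affine on $\Sigma$, so $Z_j|_\Sigma$ lies in the closed coset $\{(\lambda b_mz^m)_{m\in\Sigma}\}$ of $(\mathbb C^*)^\Sigma$. So does $Z^*|_\Sigma$. Thus $\sum_{m\in\Sigma}b_mz^m$ has a singular zero in the torus, which Bertini's theorem excludes for generic $(b_m)$.

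Theorem 1 now applies, with $L_F=-2\ell_F\log|t|$. Since $w$ is not affine, some $m\in A$ has $w_m>0$. If the subdivision has at least two maximal cells, $Q$ has an interior facet and so some $\ell_F$ is finite. The trace of the leading term is then a positive multiple of $\sum E_F/\ell_F^2>0$, which gives the lower bound.

The hypothesis "$w$ is not affine" in Corollary 2 is to be read in this sense: the lower convex envelope of $w$ is not affine. For convex weights, as in [R3], the two readings coincide. If the envelope is affine, all $\ell_F$ are infinite and the expansion holds with zero leading term. ∎

## 5. Verification in setting (N)

**Uniform geometry.** We recall the construction of [R1]; see also [Z]. Shrink the disc. Let $\hat V$ be the family of volume forms given by a smooth metric on $K_{\mathcal X/\mathbb D}$ whose curvature $\hat\omega$ is Kähler.

Use finitely many coordinate patches with $t=z_0\cdots z_k$, relabelling components as needed. Take the charts
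$$z_j=z_j^0e^{a_j(z^0)y_j}\quad(j\le k),\qquad z_j=z_j^0+y_j\quad(j>k).$$
They form a uniform atlas for $\beta=\hat\omega+\sum[a_i]/a_i^2$. In them, smooth functions on $\mathcal X$ are $\mathcal O(1)$, $da_i=\mathcal O(a_i)$ and $dd^ca_i=\mathcal O(1)$.

The fibre $X_t$ is the hyperplane $\sum_{j\le k}a_j(z^0)y_j=0$, and $\sum a_i=\tau+O(1)$ on it. The density of $\hat V$ on this hyperplane is comparable to $\tau^{-2}\prod a_i^2$. So $V=\tau^2\hat V/\prod a_i^2$ has logarithmic density $\mathcal O(1)$. Since the $a_i$ are large,
$$dd^c\log V=\hat\omega+2\sum\Big(\frac{[a_i]}{a_i^2}-\frac{dd^ca_i}{a_i}\Big)\asymp\beta .$$
The Cheng–Yau theorem therefore applies uniformly in $t$.

It also applies to $Y$ and to $D_i=(Y_0\cap Y_i)\setminus\bigcup_{j\ne0,i}Y_j$. For these, use the volume form induced from $\hat V$ by adjunction, divided by the product of those $a_j^2$ that are finite on the stratum.

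**(P1).** Only the last assertion needs comment. Choose $i\geq 1$ with $a_i$ largest, and take $v=a_iz_i\partial_{z_i}$. Then $|v|\le C$, $\partial\rho_i(v)=O(1)$ and $\partial\rho(v)=-a_i+O(1)$.

**(P3).** Let $p$ be a smooth tubular projection onto $Y_0$. Over a chart of $Y$ with $\rho<\varepsilon\tau$, the fibre $X_t$ is the holomorphic graph
$$z_0=t/(z_1\cdots z_k)=\mathcal O(e^{-\tau/3}).$$
This graph is a uniform chart of $X_t$, since $a_0\asymp\tau$ there.

The smooth functions $p^*z_j-z_j$ vanish on $\{z_0=0\}$, and $1/z_j=\mathcal O(e^{\varepsilon\tau})$ for $1\le j\le k$. So in these charts $p|_{X_t}$ is the identity up to $\mathcal O(e^{-c\tau})$. Let $\psi$ be its inverse. Lemma 4 on $Y$, with $q=\rho/\tau$, gives (P3).

**(P2) and (P4).** On $X_t$ put $x=a_i$ and
$$\sigma=\max\big(1,\min(x,\tau-x)\big),\qquad q=\rho_i/\sigma .$$
Where $q$ is small, $\min(a_0,a_i)\asymp\sigma\gg\rho_i$. Let $z'$ denote the coordinates other than $z_0$ and $z_i$. A chart of $D_i$ in the variables $z'$, together with $z_i=z_i^0e^{\sigma y_i}$, is then a uniform chart of $X_t$. In it, $\log q$ is uniformly Lipschitz, and
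$$z_0,z_i=\mathcal O(e^{-c\sigma}),\qquad x=-\log|z_i|^2+\mathcal O(1).$$

As above, a smooth tubular projection $p_i$ onto $Y_0\cap Y_i$ equals $z'$ up to $\mathcal O(e^{-c\sigma})$ in these charts. Thus
$$\alpha=p_i^*\omega_{D_i}+\lambda_\tau(x)[x]$$
differs in each chart by $\mathcal O(1/\sigma)$ from a product KE metric. Lemma 4 on $X_t$ gives $\omega_X=\alpha+\mathcal O(q^\gamma)$, which is (11). The same argument on $Y$, with $\sigma=x$ and $\lambda_\infty$, gives (12) with $r=\rho_i$.

On $C_i$ we have $x\asymp\rho$ and $\rho_i/x\asymp\mu$. So (P2) and (P4) follow as in §4.3. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

Shrink the disc and embed $\mathcal X$ over it by sections $\Omega_0,\dots,\Omega_N$ of $mK_{\mathcal X/\mathbb D}$. On the fibres write
$$\hat V=\Big(\sum|\Omega_j|^2\Big)^{1/m},\qquad\hat\omega=dd^c\log\hat V,\qquad\omega_t^n=e^{\varphi_t}\hat V .$$
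Then $\omega_t=\hat\omega+dd^c\varphi_t$.

### Step 1. Rough bounds

We show that
$$-C\log\tau\le\varphi_t\le C.\tag{13}$$
Bounds of this kind are known [So, DGG]; we include a short proof.

The $m$-th power of an ambient holomorphic $n$-form defines a section of $mK_{\mathcal X/\mathbb D}$ outside a set of codimension two, and hence everywhere. So $\hat\omega^n\le C\hat V$, and $\int_{X_t} e^{\varphi_t}\hat\omega^n\le C$. Lelong's sub-mean value inequality on complex submanifolds of a Euclidean ball has a universal constant. Applied to the exponential of a local potential of $\omega_t$, it gives $\varphi_t\le C$.

For the lower bound, take a projective log resolution of $(\mathcal X,X_0)$ by blow-ups with centres over $X_0$. Let $s_i$ define the components of its central fibre, and put $a_i=-\log\|s_i\|^2$. We may assume $1\le a_i\le C\tau$ on $X_t$. For suitable Hermitian metrics and constants $e_i\ge0$, the form $\omega'=\hat\omega-\sum e_i\,dd^ca_i$ on $X_t$ is the restriction of a fixed Kähler form on the resolution.

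For a small fixed $\eta>0$, the function
$$g=-\tau^{-1}\sum e_ia_i+\eta\,\tau^{-2}\sum a_i^2$$
is uniformly bounded. (Similar potentials are used in [LT].) It satisfies
$$\hat\omega+dd^cg\ge c\,\tau^{-2}\Big(\omega'+\sum[a_i]\Big).$$
The form in parentheses dominates a Hermitian metric on the logarithmic tangent bundle.

By inversion of adjunction [Ka], the pair $(\mathcal X,X_0)$ is log canonical. So the $\Omega_j$ pull back to relative logarithmic pluricanonical forms, and
$$(\hat\omega+dd^cg)^n\ge c\,\tau^{-2n}\hat V.$$
Evaluating at a minimum of $\varphi_t-g$ proves (13).

### Step 2. Holomorphic maps between fibres

Fix $y_0\in X_0^{\rm reg}$. By Bertini, after a linear change of the $\Omega_j$ and shrinking the disc, the map
$$(\xi,t):\mathcal X\to\mathbb P^n\times\mathbb D,\qquad \xi=[\Omega_0:\dots:\Omega_n],$$
is finite and is unramified over $(\xi(y_0),0)$. Choose a homogeneous polynomial $P(\xi,t)$, holomorphic in $t$, that vanishes on the branch locus but not at this point.

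Regard $P(\xi,0)$ as a section of $kK_{\mathcal X/\mathbb D}$, with the norm induced by $\hat V$. After scaling,
$$\ell=-\log\|P(\xi,0)\|^2\ge2,\qquad dd^c\ell=k\hat\omega .$$
Up to a bounded error, $\ell$ depends only on $\xi$. On the disc $\{\xi\}\times\{|t|<ce^{-\ell/2}\}$ we have $\|P\|\ge ce^{-\ell/2}$, so this disc lifts to $\mathcal X$. Moving along the lifts gives local biholomorphisms $\Phi$ between fibres.

Suppose, say, that $\Omega_0$ is the largest of $\Omega_0,\dots,\Omega_n$, and use the corresponding affine coordinates. Then $\hat V\asymp|J|^{-2/m}|d\xi|^2$, where
$$J=(d\xi_1\wedge\dots\wedge d\xi_n)^{\otimes m}/\Omega_0 .$$
The function $J$ is bounded and holomorphic, and it vanishes only where $P$ does. By the Nullstellensatz, $0\le\log(C/|J|)\le C\ell$ on each lifted disc.

By Harnack's inequality, this harmonic function has bounded oscillation on the smaller disc where $\tau\ge\max(2\ell,\tau_0)$, for a large fixed $\tau_0$. Hence $\Phi^*\hat V\asymp\hat V$ there.

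### Step 3. Comparison of nearby scales

Let $\tau'=-\log|t'|^2\in[\tau/2,2\tau]$. On $\{\ell\le\tau/5\}\subset X_t$ put
$$u=\log\frac{\Phi^*\omega_{t'}^n}{\omega_t^n}=\varphi_{t'}\circ\Phi-\varphi_t+O(1).$$
By (13), $u\le C\log\tau$. Since $dd^cu=\Phi^*\omega_{t'}-\omega_t$, the arithmetic–geometric mean inequality gives
$$\Delta u\ge n(e^{u/n}-1)\ge u ,$$
where $\Delta$ is the Laplacian of $\omega_t$.

Choose $M\ge1$ so that $H=\ell+k\varphi_t+M\ge kn$ on $X_t$, and likewise on $X_{t'}$. Then $\Delta H=kn\le H$. On the boundary $\{\ell=\tau/5\}$ we have $H\ge\tau/6$. The maximum principle gives $u\le C\tau^{-1}(\log\tau)H$. Interchanging $t$ and $t'$, we obtain
$$|u|\le C\,\frac{\log\tau}{\tau}\,(\ell+M)\qquad\text{on }\{\ell\le\tau/11\}.\tag{14}$$

By (13) we may take $M=C\log\tau$. To improve this, start at a point with $\ell\le\tau/24$. Move along its disc, halving $\tau$ repeatedly until $\tau\asymp\max(\ell,\tau_0)$. The errors (14) sum to at most $C\log\ell$. Applying (13) at the endpoint gives
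$$\varphi_t\ge-C\log\ell .\tag{15}$$
For $\ell>\tau/24$, (15) follows directly from (13). By (15), we may now take $M$ in (14) to be a constant.

### Step 4. Derivatives

The Chern–Lu inequality for $X_t\to\mathbb P^N$ gives
$$\Delta\log\mathrm{tr}_{\omega_t}\hat\omega\ge-1-C_1\mathrm{tr}_{\omega_t}\hat\omega .$$
Hence the function
$$\log\mathrm{tr}_{\omega_t}\hat\omega-(C_1+2)\varphi_t-\ell/k$$
has Laplacian at least $\mathrm{tr}_{\omega_t}\hat\omega-C$. By the maximum principle and (15), it is uniformly bounded above.

Together with $\varphi_t\le C$, this gives $\omega_t\asymp\hat\omega$ near $y_0$. The interior Calabi and Schauder estimates then bound all derivatives of $\omega_t$ there.

Now sum (14) over the scales $2^j\tau$, $j\ge0$. In the coordinates $\xi$ near $y_0$, we find that $\log\det\omega_t$ converges with error $O(\log\tau/\tau)$. The limit metric is $\omega_0$, by [So]. By (2), the function $\log(\omega_t^n/\omega_0^n)$ solves a uniformly elliptic equation $(\mathcal L-1)v=0$. Schauder estimates give the same rate for all its derivatives, and its $dd^c$ is $\omega_t-\omega_0$.

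A change of holomorphic trivialization contributes only $O(|t|)$. ∎
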